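\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Resonant Instability and Shear Reversal near Couette Flow in 2D Ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a nonlinear instability of Couette flow \((y,0)\) with a constant magnetic field \((\beta,0)\) for the 2D ideal incompressible magnetohydrodynamic equations on \(\mathbb T\times\mathbb R\). For every \(\beta\neq0\) and every non-analytic Gevrey class, there are arbitrarily small perturbations that reverse the shear: the solution remains smooth, but the mean velocity of the magnetic field lines acquires an arbitrarily large negative gradient. Thus the stability of the mean shear, which holds for the linearized system and for the Euler equations, fails in ideal MHD. The cause is a resonance of two counter-propagating Alfv\'en waves, made possible by an arbitrarily weak magnetic shear. For waves of amplitude \(\mu\), the reversal occurs on the sharp time scale \(\mu^{-4/3}\), and the magnetic perturbation grows to size \(\mu^{2/3}\).
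\end{abstract}

\section{Introduction}

We consider a perfectly conducting, inviscid, incompressible fluid on \(\mathbb T_x\times\mathbb R_y\), where \(\mathbb T=\mathbb R/2\pi\mathbb Z\). Its velocity \(\widetilde v\), magnetic field \(\widetilde b\), and total pressure \(\widetilde p\) obey the ideal magnetohydrodynamic (MHD) equations
\begin{equation}\label{eq:MHD}
\begin{dcases}
\p_t\widetilde v+\widetilde v\cdot\nabla\widetilde v+\nabla\widetilde p=\widetilde b\cdot\nabla\widetilde b,\\
\p_t\widetilde b+\widetilde v\cdot\nabla\widetilde b=\widetilde b\cdot\nabla\widetilde v,\\
\nabla\cdot\widetilde v=\nabla\cdot\widetilde b=0.
\end{dcases}
\end{equation}
Any pair of horizontal fields depending only on \(y\) is a steady state. We are interested in solutions with initial data
\[\widetilde v(0)=(y,0)+v_{\rm in},\qquad \widetilde b(0)=(\beta,0)+b_{\rm in},\qquad \beta\neq0.\]
A solution is called smooth if its perturbation is continuous in time with values in every Sobolev space. The usual energy method gives a unique local smooth solution, which persists while the \(H^3\) norm of the perturbation stays bounded.

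Without a magnetic field, Bedrossian--Masmoudi \cite{BM} proved that Couette flow is asymptotically stable under Gevrey perturbations of exponent greater than \(1/2\). In particular, the mean flow stays close to Couette flow in a Gevrey norm for all time. Deng--Masmoudi \cite{DM} showed that echoes cause instability below this exponent. In the Euler equations, therefore, enough regularity restores the linear picture.

For \eqref{eq:MHD}, the linear theory is also favorable. Liang--Wu--Zhai \cite{LWZ} obtained bounded horizontal components and inviscid damping of the vertical ones for \(|\beta|>1/2\). Li \cite{Li} treated every \(\beta\ne0\) and all slowly varying monotone shears, and proved sharp rates, scattering to two Alfv\'en profiles, and asymptotic completeness. Linearized problems with sheared magnetic fields were studied in \cite{HTY,RWZ,ZZZ}.

Much less is known about the nonlinear problem. With resistivity and a strong field, Zhao--Zi \cite{ZZ} proved asymptotic stability in Gevrey classes. For the ideal equations, Knobel \cite{Kn} proved that Gevrey perturbations of size \(\varepsilon\) remain under control up to times of order \(\varepsilon^{-1}\), and suggested that an instability sets in later. It is thus natural to ask whether the linear theory of \cite{Li} extends to all times for sufficiently regular small data, as it does for the Euler equations. We show that it does not.

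Let \(X(t,a,y)\) be the flow of \(\widetilde v\), with \(X(0,a,y)=(a,y)\). Our initial magnetic fields are horizontal, so the curves \(X(t,\mathbb T,y)\) are the magnetic field lines at time \(t\). We define their drift velocity by
\[V(t,y)=\frac1{2\pi}\int_{\mathbb T}\p_tX_1(t,a,y)\,da.\]
This is the horizontal velocity of the center of mass of the field line that starts at height \(y\). For Couette flow, \(\p_yV=1\), and \(V\) is constant in time in the linear approximation. The instability theorem is as follows.

\begin{theorem}[Shear reversal]\label{thm:main}
Let \(\beta\neq0\), \(0<s_0<1\), and \(\lambda_0,\varepsilon,M>0\). There exist compactly supported divergence-free fields \(v_{\rm in}\) and \(b_{\rm in}=(h(y),0)\) with
\[\big\|e^{\lambda_0\langle\nabla\rangle^{s_0}}(v_{\rm in},b_{\rm in})\big\|_{L^2}<\varepsilon,\]
and a time \(T\), such that the solution of \eqref{eq:MHD} is smooth on \([0,T]\) and
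\[\inf_{y\in\mathbb R}\p_yV(T,y)<-M.\]
\end{theorem}

We next identify the time scale. Fix \(s_1\in(s_0,1)\), and call a function \emph{Gevrey} if it has compact support and \(e^{\lambda\langle\nabla\rangle^{s_1}}f\in L^2\) for some \(\lambda>0\). Such functions have finite norm in Theorem \ref{thm:main}. Fix an odd Gevrey function \(\chi\), supported in \((-2,2)\), with \(\chi(y)=y\) on \([-1,1]\). Put
\[B(y)=\beta+\frac{\chi(y)}m,\qquad m=2n+1.\]
The steady states \(((y,0),(B,0))\) converge to the original equilibrium as \(m\to\infty\). We perturb them by taking
\begin{equation}\label{eq:mu-data}
\widetilde v(0)=(y+\mu^{4/3}\varpi(y),0)+\mu v^0,\qquad \widetilde b(0)=(B(y),0).
\end{equation}
Here \(\varpi\in C_c^\infty(\mathbb R)\), and \(v^0\in C_c^\infty\) is divergence free and has finitely many horizontal Fourier modes, all nonzero.

\begin{theorem}[Time scale and amplification]\label{thm:scale}
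Let \(\beta\ne0\), and let \(m\) be a sufficiently large odd integer.
\begin{enumerate}
\item[(i)] For every \(v^0\) and \(\varpi\) there is \(c_0>0\) such that, for all small \(\mu\), the solution with data \eqref{eq:mu-data} is smooth on \([0,c_0\mu^{-4/3}]\) and satisfies \(|\p_yV-1|\le1/2\) there.
\item[(ii)] For every \(M>0\) there are Gevrey \(v^0\) and \(\varpi\) such that, for all small \(\mu\), the solution is smooth up to \(T=\mu^{-4/3}\), and
\[\inf_y\p_yV(T,y)<-M,\qquad \|\widetilde b(T)-(B,0)\|_{L^\infty}\approx\mu^{2/3}.\]
\end{enumerate}
\end{theorem}

The magnetic shear \(B'\) is essential to our construction. The instability of order one concerns the shear \(\p_yV\): the perturbation itself remains small in \(L^\infty\) up to time \(T\). We make no claim about later times or about analytic data.

The mechanism is as follows. The two Alfv\'en channels have speeds \(y\pm B(y)\), and each of them phase mixes. However, on \([-1,1]\),
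\begin{equation}\label{eq:resonance}
(n+1)(y-B)-n(y+B)=-m\beta.
\end{equation}
The product of the mode \(n+1\) in one channel and the mode \(-n\) in the other therefore does not phase mix. It sustains a pressure wave of size \(\mu^2\) and speed \(-m\beta\). This wave reaches a distant height at which an Alfv\'en speed equals \(-m\beta\), and there it drives a wave of amplitude \(\mu^2t\) in a layer of width \(t^{-1}\). By Kelvin's circulation theorem, the drift velocity in the layer changes by \(\mu^4t^2\). Its gradient is of order one when \(t\approx\mu^{-4/3}\). Mean flows at driven MHD resonances and critical layers have been studied by formal asymptotics and numerics; see Clack--Ballai \cite{CB} and Wang--Gilbert--Mason \cite{WGM}. Here the resonance is driven by the perturbation itself.

To prove the theorems, we split the flow map into a drift and a displacement, following Andrews--McIntyre \cite{AM}. In suitable coordinates the nonlinearity then acts on each field line separately. We build approximate solutions of arbitrarily high order, in the spirit of Grenier \cite{Gr}. The main difficulty is to control the error, since the vorticity is of size \(T^{1/2}\) and the standard energy estimate permits growth like \(e^{CT^{3/2}}\). We show that the linearized flow grows at most polynomially. At low frequencies this follows from a weighted energy estimate, with weights adapted from \cite{Kn,Li}. At high frequencies we use conservation of wave action, a classical principle for wave trains \cite{BG}, which we establish separately for each Alfv\'en channel.

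We now fix notation. We write \(\ov f\) for the horizontal average of \(f\), and \((k,\eta)\) for the Fourier variables. The norm of \(H^s_xL^2_y\) is \(\|\cdot\|_s\), and \(\|\cdot\|=\|\cdot\|_0\). For \(k\ne0\) we set \(\sigma=\eta/k\). The multiplier \(\sS\) has symbol \(\langle\sigma\rangle^{-1}\) for \(k\neq0\) and vanishes for \(k=0\). Let \(\cG\) be the \(L^2\) closure of the gradients of \(C_c^\infty\) functions, let \(R\) be the orthogonal projection onto \(\cG\), and let \(\Pi_0=1-R\). For \(k\ne0\), the symbol of \(R\) is \(\langle\sigma\rangle^{-2}(1,\sigma)\otimes(1,\sigma)\). Implicit constants never depend on the large parameter \(T\), on time, or on \(k\).

Section \ref{sec2} transforms the system and proves the basic energy estimate. Section \ref{sec3} bounds the linearized flow around a nonlinear wave. Section \ref{sec4} reduces \eqref{eq:MHD} to a quasilinear model. Section \ref{sec5} analyzes the resonance and proves both theorems.

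\section{The transformed system and the basic energy estimate}\label{sec2}

Changing the sign of \(\widetilde b\), we may assume \(\beta>0\). We take the data \eqref{eq:mu-data} with \(\mu=T^{-3/4}\), and set
\[U(y)=y+T^{-1}\varpi(y),\qquad c_\pm=U\pm B=y\pm\beta+z_\pm(y).\]
The quantity \(\epsilon_0=\sum_\pm\int\langle\eta\rangle^{20}|\widehat z_\pm|\,d\eta\) is as small as we wish when first \(m\), and then \(T\), is large. From now on \(m\) is fixed and \(T\) is sufficiently large.

\subsection{Drift and displacement}

The frozen-in law gives \(\widetilde b(t,X)=B(y)\p_aX\). Hence \eqref{eq:MHD} becomes
\begin{equation}\label{eq:Lag}
\Box X+W=0,\qquad \det\nabla X=1,\qquad W=(\nabla\widetilde p)\circ X,
\end{equation}
where \(\Box=L_+L_-\) and \(L_\pm=\p_t\pm B\p_a\). Given a function \(w(t,y)\), we introduce the moving label \(x\) and the displacement \(Y\) by
\begin{equation}\label{eq:label}
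x=a+tU(y)+\int_0^tw(t',y)\,dt',\qquad X=(x,y)+Y(t,x,y).
\end{equation}
Then \(\p_a=\p_x\), and the time derivative at fixed \(a\) becomes
\[D=D_0+w\p_x,\qquad D_0=\p_t+U\p_x.\]
Thus \(L_\pm=D\pm B\p_x\). We write \(\Box_w\) when we need to display \(w\), so that \(\Box X=\Box_wY+\p_tw\,e_1\). For the choice \(w=V-U\), we have \(\ov{Y_1}=0\), and conservation of the circulation \(\ov{\p_tX\cdot\p_aX}\) reads \(w=-\ov{DY\cdot\p_xY}\). Equivalently,
\begin{equation}\label{eq:Kelvin}
w=w[Y]:=-\frac{\ov{D_0Y\cdot\p_xY}}{1+\ov{|\p_xY|^2}}.
\end{equation}

For \(|\p_xY_1|\le1/2\), define
\[C_Yf=f(x+Y_1,y),\qquad \mathcal C(Y)=C_Y^{-1}Y,\qquad \cT_Y=\begin{pmatrix}1&-\p_xY_2\\0&1+\p_xY_1\end{pmatrix}C_Y.\]
None of these operations contains a \(y\)-derivative. The chain rule, with gradients in \((x,y)\), gives
\begin{align}
\det\nabla X-1&=(1+\p_xY_1)\,C_Y\nabla\cdot\mathcal C(Y),\label{eq:id1}\\
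(\nabla X)^T\cT_Y\nabla p&=\nabla(C_Yp)+(\det\nabla X-1)(C_Y\p_yp)e_2,\label{eq:id2}\\
\mathcal C'(Y)\xi&=C_Y^{-1}\Big(\xi-\frac{\xi_1\p_xY}{1+\p_xY_1}\Big)=\cT_Y^*\xi,\label{eq:id3}\\
[L,C_Y]&=(LY_1)C_Y\p_x\qquad\text{for }L\in\{D_0,L_\pm,\p_x,\p_y\}.\label{eq:id4}
\end{align}
If \(\det\nabla X=1\), then \eqref{eq:id2} shows that \(\cT_Y\cG=(\nabla X)^{-T}\cG\) is the space of Eulerian gradients. We are therefore led to the system
\begin{equation}\label{eq:system}
\Box_{w[Y]}Y+\cT_Yg\equiv F,\qquad \nabla\cdot\mathcal C(Y)=\nabla\cdot G,\qquad \ov{Y_1}=0,\qquad g\in\cG,
\end{equation}
where \(\equiv\) denotes equality modulo fields \(\lambda(t,y)e_1\). The pair \((F,G)\) is the residual; it vanishes for an exact solution.

\subsection{The basic energy estimate}

On a given time interval, define
\begin{align*}
\|g\|_{\cZ^s}&=\|g\|_{L^\infty_tH^s_xL^2_y}+\|g\|_{L^2_tH^s_xL^2_y},\qquad \|F\|_{\cY^s}=\|F_1\|_{L^1_tH^s_xL^2_y}+\|F\|_{\cZ^s},\\
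\|\xi\|_{\cX^s}&=\sum_{j\le2}\Big(\|D_0^j\xi\|_{L^\infty_tH^s_xL^2_y}+\|(\sS D_0^j\xi_1,D_0^j\xi_2)\|_{L^2_tH^s_xL^2_y}\Big).
\end{align*}
We omit \(s\) when it is zero. For a norm \(\mathcal N\), we write \(f=O_{\mathcal N}(\nu)\) if \(\|\Gamma f\|_{\mathcal N}\le C_\Gamma\nu\) for every product \(\Gamma\) of the operators \(D_0,\p_x,T^{-1}\p_y\). For \(\mathcal N=L^p_tL^q_{x,y}\) we write \(O_{p,q}\). We will often use
\begin{equation}\label{eq:embed}
O_{p,2}(\nu)\subset O_{p,\infty}(T^{1/2}\nu),\qquad \|\sS f\|_s\lesssim\|f\|_{L^1_yH_x^{s+1}},\qquad \|g_1\|_{L^\infty_yH^s_x}\lesssim\|g\|_{s+1}\quad(g\in\cG).
\end{equation}
The last inequality follows from \(\p_yg_1=\p_xg_2\). On a subinterval of \([0,T]\), we call \((Y,w)\) \emph{admissible} if
\[Y=O_{\infty,\infty}(T^{-1/2})\cap O_{\infty,2}(T^{-3/4}),\qquad Y_2=O_{\infty,\infty}(T^{-3/4}),\qquad w=O_{\infty,\infty}(T^{-1}).\]
We call a field \emph{weak} if it is \(O_{1,\infty}(T^{-1/4})\cap O_{\infty,\infty}(T^{-1/4})\).

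The derivative of \(Y\mapsto\Box_{w[Y]}Y\) is \(\Box_w+\mathcal V\), where \(w=w[Y]\) and
\begin{equation}\label{eq:V}
\mathcal V\xi=2\omega[\xi]\,\p_xDY+\p_t\omega[\xi]\,\p_xY,\qquad \omega[\xi]=-\frac{\ov{D\xi\cdot\p_xY+DY\cdot\p_x\xi}}{1+\ov{|\p_xY|^2}}.
\end{equation}
For any admissible \((Y,w)\), we consider the linear problem
\begin{equation}\label{eq:linear}
(\Box_w+\mathcal V)\xi+g\equiv F,\qquad \nabla\cdot(\xi-G)=0,\qquad \ov{\xi_1}=0,\qquad g\in\cG.
\end{equation}

\begin{proposition}[Basic energy estimate]\label{prop:basic}
There is an absolute constant \(d_0\) such that, on \([t_0,t_1]\subset[0,T]\) and for each \(s\in\mathbb R\), solutions of \eqref{eq:linear} satisfy
\begin{equation}\label{eq:basic}
\|\xi\|_{\cX^s}+\|g\|_{\cZ^s}\lesssim\|(\xi,D_0\xi)(t_0)\|_{s+d_0}+\|F\|_{\cY^{s+d_0}}+\|G\|_{\cX^{s+d_0}}.
\end{equation}
If \(Y=w=0\), this holds on every interval, with a constant depending only on \(\beta,m,\chi,s\). Moreover, the problem is uniquely solvable for prescribed \((\Pi_0\xi,\Pi_0D\xi)(t_0)\) with zero average. If \(F=O_\cY(\nu)\), \(G=O_\cX(\nu)\), and the initial values are of size \(\nu\) in every Sobolev norm, then \(\xi=O_\cX(\nu)\) and \(g=O_\cZ(\nu)\).
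\end{proposition}

\subsection{Technical lemmas}

On the mode \(k\neq0\), a multiplier \(\mathfrak m(\sigma)\) satisfies \([iky,\mathfrak m]=-\mathfrak m'\) and
\begin{equation}\label{eq:comm}
[ikz(y),\mathfrak m(\sigma)]=-\frac i{\sqrt{2\pi}}\int_{\mathbb R}\int_0^1\zeta\,\widehat z(\zeta)\,e^{i\zeta y}\,\mathfrak m'(\sigma+\theta\zeta/k)\,d\theta\,d\zeta.
\end{equation}

\begin{lemma}[Commutators with the projection]\label{lem:comm}
Consider an iterated commutator of \(R\) with \(j\ge1\) operators among \(D_0,D,L_\pm,B\p_x\). It vanishes on the zero mode. On the mode \(k\ne0\), it equals \(R^0+R^w\), where \(R^0\) is its value for \(w=0\), and
\[\|\sS^{-\theta}R^0\sS^{\theta-2}\|_{L^2\to L^2}\lesssim1\quad(0\le\theta\le2),\qquad \|R^w\|_{L^2\to L^2}\lesssim\sum_{i=1}^j\Big(\frac{|k|}T\Big)^i.\]
If \(j=1\), then also \(\|R^w\|_{L^2\to L^2}\lesssim1\).
\end{lemma}

\begin{proof}
Every derivative of the symbol of \(R\) is \(O(\langle\sigma\rangle^{-2})\). Iterating \eqref{eq:comm} and using Peetre's inequality gives the bound for \(R^0\). In the remaining terms we first take the commutators that do not involve \(w\). Each other commutator is with some \(ik\p_t^lw\), which has norm \(O(|k|/T)\). Finally, \([R,w\p_x]\) is self-adjoint and exchanges \(\cG\) and \(\cG^\perp\). For divergence-free \(f\), it equals \(\nabla\Delta^{-1}(\p_yw\,\p_xf_2)\), and \(\p_yw\) is bounded.
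\end{proof}

The next lemma shows that the nonlinear terms in \eqref{eq:system} gain a power of \(T\), apart from those involving \(w\).

\begin{lemma}[Nonlinear estimates]\label{lem:nonlinear}
Let \(Y\) be admissible and \(g\in\cG\). Then
\[\|(\cT_Y-1)g\|_{\cY^s}\lesssim T^{-1/4}\|g\|_{\cZ^{s+4}},\qquad \|(\cT_Y^*-1)\xi\|_{\cX^s}\lesssim T^{-1/4}\|\xi\|_{\cX^{s+4}}.\]
The same gain holds in the classes \(O_\cX,O_\cY,O_\cZ\).
\end{lemma}

\begin{proof}
Write \(C_Y-1=\int_0^1Y_1C_{\theta Y}\p_x\,d\theta\). For fixed \((t,y)\), the diagonal entries of \(\cT_Y-1\) and \(\cT_Y^*-1\) map \(H_x^{s+1}\) to \(H_x^s\), with norm controlled by finitely many \(x\)-derivatives of \(Y_1\). The off-diagonal entry is controlled in the same way by \(Y_2\). We measure \(Y_1\) either in \(L^2_y\) or in \(L^\infty_y\). For \(F=(\cT_Y-1)g\) and \(G=(\cT_Y^*-1)\xi\), \eqref{eq:embed} then gives
\begin{gather*}
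\|F_1\|_s\lesssim T^{-3/4}\|g\|_{s+2},\qquad \|F\|_s\lesssim T^{-1/2}\|g\|_{s+1},\qquad \|G\|_s\lesssim T^{-1/2}\|\xi\|_{s+1},\\
\|\sS G_1\|_s\lesssim T^{-3/4}\|\xi\|_{s+2},\qquad \|G_2\|_s\lesssim T^{-3/4}\|\xi\|_{s+1}+T^{-1/2}\|\xi_2\|_{s+1}.
\end{gather*}
H\"older's inequality in time costs at most \(T^{1/2}\), and only on the terms with a factor \(T^{-3/4}\). By \eqref{eq:id4}, derivatives produce terms of the same form.
\end{proof}

\subsection{Proof of Proposition \ref{prop:basic}}

\begin{proof}
We first omit \(\mathcal V\). The zero mode is given by \(\ov\xi=(0,\ov{G_2})\) and \(\ov g=(0,\ov{F_2}-\p_t^2\ov{G_2})\), so we fix \(k\ne0\).

\step{Step 1. The weighted energy.} Set \(u^\pm=\Pi_0L_\pm\xi\) and \(K_\pm=[R,L_\pm]\). Since \(R\xi=RG\), we have
\begin{gather}
L_\pm\xi=u^\pm+r^\pm,\qquad r^\pm=K_\pm\xi+L_\pm RG,\qquad \Pi_0L_\mp u^\pm=\Pi_0F+K_\mp r^\pm,\label{eq:u}\\
\xi=\frac{u^+-u^-}{2ik\beta}-\frac1{m\beta}\Pi_0(\chi\xi)+RG.\label{eq:xi}
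\end{gather}
These equations form a first-order system for \((\Pi_0\xi,u^+)\) whose generator is a bounded perturbation of \(-iky\). This gives existence and uniqueness. The term containing \(\chi\) in \eqref{eq:xi} is \(O(\epsilon_0)\) relative to \(\xi\), in \(L^2\) and in the weighted norms below. Define
\[\mathfrak m=\exp\Big(\frac{1+2/\beta}{|k|}\arctan\sigma\Big),\qquad \mathcal E=\sum_\pm\|\mathfrak m^{1/2}u^\pm\|^2,\qquad \mathcal D=\sum_\pm\|\sS\mathfrak m^{1/2}u^\pm\|^2.\]
Then
\[\frac d{dt}\mathcal E=\sum_\pm\big\langle[L_\mp,\mathfrak m]u^\pm,u^\pm\big\rangle+2\re\sum_\pm\big\langle F+K_\mp r^\pm,\mathfrak mu^\pm\big\rangle.\]

Suppose first that \(z_\pm,w,F,G\) vanish. The first sum is \(-(1+2/\beta)\mathcal D/|k|\). The operators \(K_\pm\) are multipliers of norm \(\langle\sigma\rangle^{-2}\), so by \eqref{eq:xi} the second sum is at most \(2\mathcal D/(\beta|k|)\). By \eqref{eq:comm} and Peetre's inequality, restoring \(z_\pm\) changes the result by \(O(\epsilon_0\mathcal D/|k|)\).

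Next, \(|\mathfrak m-1|\lesssim|k|^{-1}\), so \([ikw,\mathfrak m]\) has norm \(O(T^{-1})\). Lemma \ref{lem:comm} shows that \(K^w=[R,w\p_x]\) satisfies \(\|K^w\|^2\lesssim|k|/T\). Its contribution is therefore bounded by
\[\frac C{|k|}\big(\|K^w\|\mathcal E^{1/2}\mathcal D^{1/2}+\|K^w\|^2\mathcal E\big)\le\frac{\mathcal D}{8|k|}+\frac CT\mathcal E.\]
For the sources we use \(\|u_2^\pm\|\le\|\sS u^\pm\|\) and the self-adjointness of \(K_\pm\). Altogether,
\[\frac d{dt}\mathcal E+\frac{\mathcal D}{2|k|}\lesssim\frac{\mathcal E}T+\|F_1\|\mathcal E^{1/2}+|k|\Big(\|F_2\|^2+\|RG\|^2+\sum_\pm\|L_\pm RG\|^2\Big).\]
The term \(\mathcal E/T\) is absent if \(w=0\).

\step{Step 2. The remaining quantities.} We have
\[\|Rf\|\le\|\sS f_1\|+\|f_2\|,\qquad \|f_2\|\le\|\sS f\|+\|Rf\|.\]
With Lemma \ref{lem:comm}, the first inequality bounds \(RG\) and its first two \(D\)-derivatives in \(\cZ\) by the \(\cX^{2}\) norm of \(G\). Gronwall's inequality, \eqref{eq:u}, and \eqref{eq:xi} now control the terms with \(j\le1\) in \(\|\xi\|_\cX\). The pressure and the second derivative are given by
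\begin{equation}\label{eq:g}
g=RF-\Box_wRG+[\Box_w,R]\xi,\qquad D^2\xi=B^2\p_x^2\xi-g+F.
\end{equation}
The commutator contains at most one time derivative of \(\xi\) and is bounded by Lemma \ref{lem:comm}. Each step loses a fixed power of \(|k|\). Summing over \(k\) proves \eqref{eq:basic} without \(\mathcal V\).

\step{Step 3. The term \(\mathcal V\) and higher derivatives.} For all \(s,s'\),
\[\|\mathcal V\xi\|_{s'}\lesssim T^{-1}\sum_{j\le2}\|D_0^j\xi\|_s.\]
Hence \(\mathcal V\xi\) can be treated as a source with no loss of derivatives. Its \(L^1_t\) norm is handled by Gronwall's inequality, and its \(\cZ\) norm is absorbed because it carries a factor \(T^{-1/2}\). Picard iteration gives existence.

The operator \(T^{-1}\p_y\) preserves \(\cG\) and the constraint. Its commutator with \(\Box_w+\mathcal V\) contains a factor \(T^{-1}\), at most two time derivatives, and no \(y\)-derivative. Thus \eqref{eq:basic} bounds the scaled \(y\)-derivatives inductively. Higher time derivatives follow by applying \(D^j\) to \eqref{eq:g} and using Lemma \ref{lem:comm}.
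\end{proof}

\subsection{The linear waves}

Write \(|\xi|_\infty=\|\xi\|_{L^\infty}+\|D_0\xi\|_{L^\infty}\). Suppose that \(\xi\) solves \eqref{eq:linear} with \(Y=w=G_2=0\), and that only a fixed finite set of nonzero modes occurs. We integrate \(L_+L_-\xi_1=F_1-g_1\) along characteristics, and apply the Sobolev inequality to \(\p_y\xi_2=\p_x(G_1-\xi_1)\). By \eqref{eq:embed}, this gives
\begin{equation}\label{eq:sup}
|\xi(t)|_\infty\lesssim|\xi(0)|_\infty+\int_0^t\big(\|g\|+\|F_1\|_{L^\infty}\big)dt'+\|\xi\|_{\cX[0,t]}+\|G\|_{\cX[0,t]}.
\end{equation}
Let \((\xi^L,g^L)\) be the solution with \(F=G=0\), \(\xi^L(0)=0\), and \(D_0\xi^L(0)=T^{-3/4}v^0\).

\begin{lemma}[Decay of the linear pressure]\label{lem:waves}
Let \(\mathfrak n(\sigma)=1+(\sigma+\langle\sigma\rangle)^4\). For \(N\ge1\),
\begin{equation}\label{eq:decay}
\|g^L(t)\|\lesssim T^{-3/4}(N+t)^{-2}\,\|\mathfrak n(\sigma+N/2)^{1/2}v^0\|,
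\end{equation}
uniformly in \(N\). Moreover, on \([0,T]\),
\[\xi^L=O_\cX(T^{-3/4})\cap O_{\infty,\infty}(T^{-3/4}),\qquad g^L=O_\cZ(T^{-3/4})\cap O_{1,2}(T^{-3/4}).\]
\end{lemma}

\begin{proof}
Repeat Step 1 with \(\mathfrak m\) replaced by \(\mathfrak m\,\mathfrak n(\sigma+(N+t)/2)\). The commutator of this weight with \(\p_t+iky\) is \(-\mathfrak m'\mathfrak n-\frac12\mathfrak m\mathfrak n'\). Both \(\mathfrak m'\mathfrak n\) and \(\mathfrak m\mathfrak n'\) are positive and change by at most a factor \(C\langle\zeta\rangle^{10}\) under a shift by \(\zeta\). The errors from \eqref{eq:comm} are therefore absorbed as before, and the weighted energy is non-increasing. Since
\[\langle\sigma\rangle^{-2}\lesssim(N+t)^{-2}\mathfrak n\big(\sigma+(N+t)/2\big)^{1/2},\]
the right-hand side of \eqref{eq:decay} bounds \(\sS^2\xi^L\) and \(\sS^2D_0\xi^L\). Now \eqref{eq:g} and Lemma \ref{lem:comm}, with \(\theta=0\), give \eqref{eq:decay}. By induction they also give \(\|D_0^jg^L\|\lesssim T^{-3/4}\langle t\rangle^{-2}\).

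The \(O_\cX\) and \(O_\cZ\) bounds come from Proposition \ref{prop:basic}. Interpolating with them in \(y\), we obtain \(\|\Gamma g^L\|\lesssim T^{-3/4}\langle t\rangle^{-3/2}\) for every \(\Gamma\). Finally, apply \eqref{eq:sup} inductively to \((T^{-1}\p_y)^j\xi^L\), and use the equation for higher time derivatives.
\end{proof}

\section{The linearized flow around a nonlinear wave}\label{sec3}

In this section \(X\) is the flow of a smooth solution on \([0,T']\), with \(T'\le T\). We assume:
\begin{equation}\label{eq:A}
\text{for some \(w\), the pair \((Y,w)\) in \eqref{eq:label} is admissible, and \(W\) is weak.}\tag{A}
\end{equation}
Only finitely many derivatives and Sobolev indices occur below. Thus \eqref{eq:A} is needed only for derivatives up to an absolute order \(j_0\).

Let \(1-\Pi(t)\) be the orthogonal projection onto \(\cT_Y\cG\), and let \(Q=(\nabla^2\widetilde p)\circ X\). The linearization of \eqref{eq:Lag} is
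\begin{equation}\label{eq:lin}
\Pi(\Box+Q)\xi=0,\qquad \Pi\xi=\xi.
\end{equation}
We measure its real solutions by \(E_s=\|\xi\|_s+\|D\xi\|_{s-1}\).

\begin{proposition}[Polynomial growth]\label{prop:poly}
Under \eqref{eq:A}, solutions of \eqref{eq:lin} satisfy \(E_{1/2}(t)\le T^3E_{1/2}(t_0)\) for \(0\le t_0\le t\le T'\).
\end{proposition}

\subsection{The projection and the Hessian}

Let \(\Pi^{(j)}\) denote any iterated commutator of \(\Pi\) with \(j\) operators among \(L_\pm,\p_x\).

\begin{lemma}[Regularity of the projection]\label{lem:Pi}
With \(\kappa=1/17\),
\[\|\Pi^{(j)}f\|\lesssim T^{8j}\|f\|,\qquad \|\Pi^{(j)}f\|_s\lesssim\|f\|_{s+(1-\kappa)j}.\]
\end{lemma}

\begin{proof}
For an invertible operator \(A\), the orthogonal projection onto \(A\cG\) is
\begin{equation}\label{eq:proj}
AR\,(RA^*AR+\Pi_0)^{-1}RA^*.
\end{equation}
First use the labels \((a,y)\) and \(A=(\nabla X)^{-T}\). Then \(A\), \(A^{-1}\), and the \((t,a)\)-derivatives of \(A\) are \(O(T)\). The commutators of \(R\) with \(\p_t\pm B\p_a\) are bounded by Lemma \ref{lem:comm}. The inverse in \eqref{eq:proj} has norm \(O(T^2)\). Leibniz's rule gives the bound \(T^{4+4j}\), which proves the first estimate.

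Next use the labels \((x,y)\) and \(A=\cT_Y\). Consider the operators \(S\) whose iterated commutators satisfy
\begin{equation}\label{eq:class}
\|S^{(j)}f\|_s\lesssim\sum_{i=0}^jT^{-i/2}\|f\|_{s+i}\qquad(j\ge0).
\end{equation}
This class is closed under products and under inverses that are bounded in the norms \(\|\cdot\|_s\). It contains \(R\) by Lemma \ref{lem:comm}, and it contains \(\cT_Y\) and \(\cT_Y^*\) by \eqref{eq:id4}. Moreover, \(\cT_Y^*\cT_Y\) is multiplication by a matrix \(1+O_{\infty,\infty}(T^{-1/2})\). Hence the inverse in \eqref{eq:proj} is given by a Neumann series, and \(\Pi\) satisfies \eqref{eq:class}.

This proves the second estimate when \(f\) has frequencies \(|k|\le T^{1/2}\). On the remaining frequencies, \eqref{eq:class} gives \(\|\Pi^{(j)}f\|_s\lesssim T^{-j/2}\|f\|_{s+j}\). Interpolate this with the first estimate, with weights \(16/17\) and \(1/17\). The powers of \(T\) cancel.
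\end{proof}

\begin{lemma}[Reduction of the Hessian]\label{lem:Q}
There is an operator \(\mathcal Q=M_0+M_1\p_x\), with weak matrices \(M_0,M_1\), such that \(\Pi Q\xi=\Pi\mathcal Q\xi\) whenever \(\Pi\xi=\xi\).
\end{lemma}

\begin{proof}
Write \(\xi=\alpha\,\p_aX+\varrho\,e_2\), where \(\alpha=\xi_1/\p_aX_1\) and \(\varrho=\xi_2-\alpha\p_aX_2\). Let \(\nabla_E=(\p_1,\p_2)\) be the Eulerian gradient. Then \(\p_aX\cdot\nabla_E=\p_a\) and \(\nabla_E\cdot\p_aX=0\). Consequently,
\[Q\xi=\alpha\,\p_aW-W_2\nabla_E\varrho+\nabla_E(\varrho W_2),\]
and \(\Pi\) annihilates the last term. Since \(\nabla_E\cdot\xi=0\),
\[\p_2\varrho=-\p_a\alpha,\qquad \p_1\varrho=(\p_a\varrho+\p_aX_2\,\p_a\alpha)/\p_aX_1.\]
Thus the first two terms have the required form.
\end{proof}

\subsection{The high-frequency estimate}

The next lemma reduces Proposition \ref{prop:poly} to an estimate in an arbitrarily weak norm. Suprema are taken over \([t_0,T']\).

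\begin{lemma}[Wave action]\label{lem:action}
For each fixed \(r>0\), solutions of \eqref{eq:lin} satisfy
\[\sup E_{1/2}\lesssim E_{1/2}(t_0)+T\sup E_{-r}.\]
\end{lemma}

\begin{proof}
We say that an expression \(f\), linear in \(\xi\), has \emph{order} \(\ell\) if \(\|f(t)\|_{s-\ell}\lesssim E_s(t)\) for all \(s\) under consideration. The horizontal average of such an expression has arbitrarily negative order.

\step{Step 1. Mixed derivatives.} We claim that
\begin{equation}\label{eq:mixed}
L_+^iL_-^j\xi\quad\text{has order}\quad i+j-\kappa\min(i,j).
\end{equation}
This is clear for \(i+j\le1\), and we argue by induction on \(i+j\). If \(i,j\ge1\), apply \(L_+^{i-1}L_-^{j-1}\) to
\[\Box\xi=[\Box,\Pi]\xi-\Pi\mathcal Q\xi.\]
The commutator gives terms \(\Pi^{(i'+j')}L_+^{i-i'}L_-^{j-j'}\xi\) with \((i',j')\ne(0,0)\). Each derivative on \(\Pi\) saves \(\kappa\) by Lemma \ref{lem:Pi}, and it lowers \(\min(i,j)\) by at most one. So these terms have the stated order. The terms with \(\mathcal Q\) are better, because \(\mathcal Q\) is of first order. If \(j=0\), write \(L_+^i=L_+^{i-1}(L_-+2B\p_x)\) and use the cases already proved. The case \(i=0\) is symmetric.

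\step{Step 2. Separation of the channels.} Fix an integer \(p\) with \(\kappa p\ge r+2\). Since \(L_+-L_-=2B\p_x\), we have \(\xi-\ov\xi=\xi^++\xi^-\), where
\[\xi^+=(2B\p_x)^{1-2p}\sum_{l=p}^{2p-1}\binom{2p-1}lL_+^{2p-1-l}(-L_-)^l(\xi-\ov\xi),\]
and \(\xi^-\) is the corresponding sum over \(0\le l<p\). Call \(f\) \emph{\(\pm\)-polarized of order \(\ell\)} if \(L_\pm^iL_\mp^jf\) has order \(\ell+i+j-\kappa\min(i,p)\) for all \(i,j\). By \eqref{eq:mixed}, \(\xi^\pm\) and \(\Box\xi^\pm\) are \(\pm\)-polarized of orders \(0\) and \(2\), respectively. By Lemma \ref{lem:Pi}, \(\Pi\) preserves polarization.

If \(f^\pm\) are \(\pm\)-polarized of order \(\ell\), then
\begin{equation}\label{eq:separate}
\|f^\pm\|_s\lesssim E_{s+\ell-\kappa p}+\sum_{i+j=2p}\|L_+^iL_-^j(f^++f^-)\|_{s-2p}.
\end{equation}
Indeed, on nonzero modes expand \(f^+=(2B\p_x)^{-2p}(L_+-L_-)^{2p}f^+\). A term with at least \(p\) factors \(L_+\) gains \(\kappa p\) derivatives. In every other term, substitute \(f^+=(f^++f^-)-f^-\) and use the polarization of \(f^-\).

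We apply \eqref{eq:separate} twice. The sum of the fields \((1-\Pi)\xi^\pm\) is \(-(1-\Pi)\ov\xi\), and the sum of the fields \(\Pi\Box\xi^\pm\) is \(-\Pi\mathcal Q\xi-\Pi\Box\ov\xi\). Hence
\begin{equation}\label{eq:channels}
\|(1-\Pi)\xi^\pm\|_{3/2}\lesssim E_{-r},\qquad \|\Pi\Box\xi^\pm\|_{-1/2}\lesssim E_{-r}+\mathsf w(t)E_{1/2}.
\end{equation}
Here \(\mathsf w\) bounds finitely many derivatives of \(M_0,M_1\), so \(\int\mathsf w\,dt\lesssim T^{-1/4}\).

Let \(P\) be the projection onto the modes \(k>0\). Applying Lemma \ref{lem:Pi} to commutators with \(\p_x\), we find that the block of \(\Pi\) from mode \(k\) to mode \(k'\) has norm \(O(|k-k'|^{-j}\langle k\rangle^{(1-\kappa)j})\). If exactly one of \(k,k'\) is positive, this decays faster than any power of \(|k|+|k'|\). Thus \([P,\Pi]\) is smoothing in \(x\), uniformly in \(T\), and \eqref{eq:channels} also holds for \(\zeta^\pm=P\xi^\pm\).

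\step{Step 3. The action.} Define \(\mathcal N^\pm=\im\langle D\zeta^\pm,\zeta^\pm\rangle\). Then
\[\frac d{dt}\mathcal N^\pm=\im\langle\Box\zeta^\pm,\zeta^\pm\rangle=\im\langle\Pi\Box\zeta^\pm,\zeta^\pm\rangle+\im\langle\Box\zeta^\pm,(1-\Pi)\zeta^\pm\rangle.\]
By \eqref{eq:channels}, this is \(O(E_{-r}E_{1/2}+\mathsf wE_{1/2}^2)\). On the other hand, \(D\xi^\pm=\mp B\p_x\xi^\pm+L_\pm\xi^\pm\), and the last term has order \(1-\kappa\). Therefore
\[\mp\mathcal N^\pm=\langle B|\p_x|\zeta^\pm,\zeta^\pm\rangle+O(E_{1/2-\kappa}E_{1/2}).\]
Since \(\xi^\pm\) are real, interpolation gives
\[E_{1/2}^2\lesssim|\mathcal N^+|+|\mathcal N^-|+E_{-r}^2,\qquad |\mathcal N^\pm|\lesssim E_{1/2}^2.\]
Integrate in time and absorb the term containing \(\mathsf w\).
\end{proof}

\subsection{Proof of Proposition \ref{prop:poly}}

\begin{proof}
We first remove the drift from \(\xi\). Differentiating \eqref{eq:Lag} gives \((\Box+Q)\p_aX=0\). Set
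\[\theta=\ov{\xi_1},\qquad \xi'=\xi-\theta\,\p_aX.\]
Then \(\ov{\xi_1'}=0\) and \(\Pi\xi'=\xi'\). By Lemma \ref{lem:Q}, for some \(g\in\cG\),
\begin{equation}\label{eq:xiprime}
\Box\xi'+\mathcal Q\xi'+\p_t^2\theta\,\p_aX+2\p_t\theta\,\p_xDY+\cT_Yg=0.
\end{equation}
The scalar product of an Eulerian gradient with \(\p_aX\) has zero horizontal average. Since \(Q\) is symmetric, it follows that
\[\mathcal K(y)=\ov{D\xi\cdot\p_aX-\xi\cdot D\p_aX}\]
is independent of time, and \(\|\mathcal K\|\lesssim E_{1/2}(t_0)\). Substituting \(\xi=\xi'+\theta\p_aX\), we find
\begin{equation}\label{eq:theta}
\p_t\theta=\omega[\xi']+\frac{\mathcal K}{1+\ov{|\p_xY|^2}}.
\end{equation}
Thus \((\xi',g)\) solves \eqref{eq:linear} with
\[G=(1-\cT_Y^*)\xi',\qquad F=(1-\cT_Y)g-\mathcal Q\xi'+F^{\mathcal K},\qquad \|F^{\mathcal K}\|_{\cY^s}\lesssim T^{1/2}E_{1/2}(t_0).\]

Let \(\mathcal M_s=\|\xi'\|_{\cX^s}+\|g\|_{\cZ^s}\) and \(d=d_0+4\). Proposition \ref{prop:basic} and Lemma \ref{lem:nonlinear} give
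\[\mathcal M_{s-d}\lesssim T^{1/2}E_{1/2}(t_0)+T^{-1/4}\mathcal M_s\qquad(s\le-2).\]
Also \(\mathcal M_{-2}\lesssim T^{1/2}\sup E_{1/2}\), by \eqref{eq:mixed} and \eqref{eq:xiprime}. Iterating twelve times and setting \(r=2+12d\), we obtain
\[\mathcal M_{-r}\lesssim T^{1/2}E_{1/2}(t_0)+T^{-5/2}\sup E_{1/2}.\]
Recovering \(\theta\) from \eqref{eq:theta} costs a factor \(T\). Lemma \ref{lem:action} costs another, so
\[\sup E_{1/2}\lesssim T^{5/2}E_{1/2}(t_0)+T^{-1/2}\sup E_{1/2}.\]
The proposition follows for large \(T\).
\end{proof}

We need a version with sources. In the labels \((a,y)\), introduce the symmetric bilinear forms
\[\mathcal A(\xi,\zeta)=\sum_{i=1}^2(\Box\xi_i\nabla\zeta_i+\Box\zeta_i\nabla\xi_i),\qquad \mathcal B(\xi,\zeta)=\nabla\cdot\big(\operatorname{adj}(\nabla\xi)\,\zeta\big),\]
where \(\operatorname{adj}\) is the adjugate matrix. Then \eqref{eq:Lag} says that \(\mathcal A(X,X)\in\cG\) and \(\frac12\mathcal B(X,X)=1\). Set
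\[\tn\xi=\sup_{[0,T']}\big(\|\xi\|+\|L_+\xi\|+\|L_-\xi\|+\|\Box\xi\|\big).\]

\begin{lemma}[The inhomogeneous problem]\label{lem:inhom}
Assume \eqref{eq:A}. If \(\mathcal A(X,\xi)\in f+\cG\), \(\mathcal B(X,\xi)=\nabla\cdot G\), and \(\xi(0)=\p_t\xi(0)=0\), then
\[\tn\xi\le T^C\big(\sup\|f\|+\tn G\big)\]
for an absolute constant \(C\).
\end{lemma}

\begin{proof}
Modulo \(\cG\), we have \(\mathcal A(X,\xi)=(\nabla X)^T(\Box+Q)\xi\). Hence \(\zeta=\xi-(\nabla X)G\) satisfies \(\Pi\zeta=\zeta\) and \(\Pi(\Box+Q)\zeta=\Pi f'\). Both \(f'\) and the initial data of \(\zeta\) obey the asserted bound, since \(Q\) and the derivatives of \(X\) are polynomially bounded in \(T\). Duhamel's formula and Proposition \ref{prop:poly} then bound \(\|\zeta\|\).

Put \(\Pi_\pm=[L_\pm,\Pi]\) and \(u^\pm=\Pi L_\pm\zeta\). As in \eqref{eq:u},
\[\Pi L_\mp u^\pm=\Pi(f'-Q\zeta)+\Pi_\mp\Pi_\pm\zeta.\]
The \(L^2\) energy identity and Lemma \ref{lem:Pi} bound \(u^\pm\). Finally, \(L_\pm\zeta=u^\pm+\Pi_\pm\zeta\) and \(\Box\zeta=[\Box,\Pi]\zeta+\Pi(f'-Q\zeta)\).
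\end{proof}

\section{The quasilinear approximation}\label{sec4}

The leading nonlinear effects are the self-interaction of \(\xi^L\) in the constraint and the feedback of the drift. They are described by the model
\begin{equation}\label{eq:model}
\begin{dcases}
\Box_0\xi^Q+g^Q=-2w^Q\p_xD_0\xi^Q,\qquad w^Q=-\ov{D_0\xi^Q\cdot\p_x\xi^Q},\\
\nabla\cdot(\xi^Q-G^0)=0,\qquad G^0=\xi_1^L\p_x\xi_1^L\,e_1,
\end{dcases}
\end{equation}
with \(g^Q\in\cG\) and \(\xi^Q(0)=D_0\xi^Q(0)=0\). Only the finitely many modes of \(G^0\) occur, and they are nonzero. By \eqref{eq:embed} and Lemma \ref{lem:waves}, \(G^0=O_\cX(T^{-1})\).

\subsection{Solvability of the model}

\begin{lemma}[Continuation]\label{lem:model}
Fix \(A>0\). The solution of \eqref{eq:model} exists on \([0,T]\) for as long as \(|\xi^Q|_\infty\le AT^{-1/2}\). On that interval,
\begin{equation}\label{eq:tame}
\sum_{i\le j}\|(T^{-1}\p_y)^i\xi^Q\|_\cX\le C_{A,j}\sum_{i\le j}\|(T^{-1}\p_y)^iG^0\|_\cX,
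\end{equation}
and \(\xi^Q=O_\cX(T^{-1})\), \(g^Q=O_\cZ(T^{-1})\).
\end{lemma}

\begin{proof}
As in \eqref{eq:u}, the model is a semilinear first-order system in \(H^j(\mathbb R)\), so it is locally solvable. The nonlinearity is cubic in \((\xi^Q,D_0\xi^Q)\). By the Moser product estimate, its scaled \(H^j_y\) norm is at most \(CA^2T^{-1}\) times that of \((\xi^Q,D_0\xi^Q)\). Proposition \ref{prop:basic}, with \(Y=w=0\), and Gronwall's inequality give \eqref{eq:tame}. Higher time derivatives follow from \eqref{eq:g}, since the nonlinearity contains only one time derivative.
\end{proof}

\subsection{Validity of the model}

\begin{proposition}[Nonlinear approximation]\label{prop:valid}
Suppose that \(|\xi^Q|_\infty\le AT^{-1/2}\) on \([0,T]\), with \(A\) independent of \(T\). Then, for large \(T\), the solution of \eqref{eq:MHD} is smooth on \([0,T]\). Uniformly on this interval,
\begin{gather}
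|V-U-w^Q|+T^{-1}|\p_y(V-U-w^Q)|\lesssim T^{-5/4},\label{eq:valid1}\\
|X_2-y|+\Big|\sup_a|\p_aX-e_1|-\sup_x|\p_x\xi^Q|\Big|\lesssim T^{-3/4}.\label{eq:valid2}
\end{gather}
\end{proposition}

\begin{proof}
\step{Step 1. The first approximation.} Set \(Y=\xi^L+\xi^Q\), \(g=g^L+g^Q\), and \(w=w[Y]\). We claim that \((Y,w)\) is admissible, that \(g\) is weak, and that the residual in \eqref{eq:system} satisfies
\begin{equation}\label{eq:residual}
F=O_\cY(\nu),\qquad G=O_\cX(\nu),
\end{equation}
with \(\nu=T^{-5/4}\).

The constraint gives \(\p_y\xi_2^Q=O_{\infty,2}(T^{-1})\). Since \(\xi_2^Q=O_\cZ(T^{-1})\), the inequality \(\|f\|_{L^\infty}^2\le2\|f\|_{L^2}\|f'\|_{L^2}\) yields
\[\xi_2^Q=O_{\infty,\infty}(T^{-1})\cap O_{2,\infty}(T^{-3/4}).\]
The second component of \eqref{eq:model} then gives \(g_2^Q=O_{2,\infty}(T^{-3/4})\), while \(g_1^Q=O_{2,\infty}(T^{-1})\) by \eqref{eq:embed}. Together with Lemma \ref{lem:waves} and \eqref{eq:embed}, this proves the first two claims. We also have
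\[w=O_{\infty,2}(T^{-3/2}),\qquad w-w^Q=O_{\infty,\infty}(T^{-5/4}),\qquad \p_tw^Q=-\ov{\Box_0\xi^Q\cdot\p_x\xi^Q}=O_\cZ(T^{-3/2}).\]
The first residual is
\[F=(\Box_w-\Box_0)\xi^L+\big[(\Box_w-\Box_0)\xi^Q-2w^Q\p_xD_0\xi^Q\big]+(\cT_Y-1)g^Q+(\cT_Y-1)g^L,\]
where \(\Box_w-\Box_0=2w\p_xD_0+\p_tw\,\p_x+w^2\p_x^2\). The displayed bounds show that the first two terms are \(O_\cY(T^{-5/4})\). For the third we use Lemma \ref{lem:nonlinear}. For the fourth we use \(Y=O_{\infty,\infty}(T^{-1/2})\) and the \(O_{1,2}\) and \(O_\cZ\) bounds on \(g^L\).

By \eqref{eq:id3}, we may take
\[G=\int_0^1(\cT^*_{\xi^L+\theta\xi^Q}-1)\xi^Q\,d\theta+\big[\mathcal C(\xi^L)-\xi^L+G^0\big].\]
The integral is \(O_\cX(T^{-5/4})\) by Lemma \ref{lem:nonlinear}. The first component of the bracket is cubic in \(\xi^L\), and the second is a product of \(\xi_1^L\) and \(\xi_2^L\). Hence the bracket is \(O_\cX(T^{-3/2})\).

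\step{Step 2. Improving the residual.} Suppose that the three claims of Step 1 hold with some \(\nu\le T^{-5/4}\), and that \(G\) vanishes to second order at \(t=0\). Let \((\xi,g')\) solve \eqref{eq:linear} with sources \((-F,-G)\) and zero initial data. Then \(\xi=O_\cX(\nu)\) and \(g'=O_\cZ(\nu)\). By \eqref{eq:embed}, the new approximation \((Y+\xi,g+g')\) is again admissible, with weak pressure. Its residual is
\begin{align*}
F^{\rm new}={}&\big[\Box_{w[Y+\xi]}(Y+\xi)-\Box_wY-(\Box_w+\mathcal V)\xi\big]+(\cT_{Y+\xi}-1)g'+(\cT_{Y+\xi}-\cT_Y)g,\\
G^{\rm new}={}&\int_0^1(\cT^*_{Y+\theta\xi}-1)\xi\,d\theta.
\end{align*}
Each term in the bracket contains two factors of \(\xi\) and a further factor of size \(T^{-1/2}\). The bracket is therefore \(O_{\infty,2}(\nu^2)\subset O_\cY(T\nu^2)\). The other terms gain \(T^{-1/4}\), by Lemma \ref{lem:nonlinear} and because \(g\) is weak. Thus \(\nu\) is replaced by \(T^{-1/4}\nu\), and \(G^{\rm new}\) again vanishes to second order at \(t=0\).

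Given \(J\), finitely many steps produce \((Y,g)\) satisfying \eqref{eq:residual} with \(\nu=T^{-J}\), and
\begin{equation}\label{eq:close}
Y-\xi^Q=O_{\infty,\infty}(T^{-3/4}),\qquad w[Y]-w^Q=O_{\infty,\infty}(T^{-5/4}).
\end{equation}
Define \(X^{\rm ap}\) by \eqref{eq:label} with \(w=w[Y]\). It has the same initial position and velocity as \(X\), and its drift velocity is \(U+w\).

The first equation of \eqref{eq:system} reads \(\Box_wY+\cT_Yg+\lambda e_1=F\) for some \(\lambda(t,y)\). Take the scalar product with \(e_1+\p_xY\) and average. By \eqref{eq:Kelvin} and \eqref{eq:id2}, we obtain \(\lambda=\p_tw+O_\cZ(T^{-J})\). Hence \eqref{eq:id1}, \eqref{eq:id2}, and Piola's identity give
\[\tfrac12\mathcal A(X^{\rm ap},X^{\rm ap})\in f^{\rm ap}+\cG,\qquad \tfrac12\mathcal B(X^{\rm ap},X^{\rm ap})=1+\nabla\cdot G^{\rm ap}.\]
The \((t,a,y)\)-derivatives of order \(j\) of \(f^{\rm ap}\) and \(G^{\rm ap}\) are \(O(T^{C_j-J})\) in \(L^2\). Those of \(X^{\rm ap}-(a+ty,y)\) are \(O(T^{C_j})\) in \(L^2\cap L^\infty\). The exponents \(C_j\) do not depend on \(J\).

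\step{Step 3. The exact solution.} Let \(Z=X-X^{\rm ap}\), so that
\begin{equation}\label{eq:Z}
\mathcal A(X^{\rm ap},Z)+\tfrac12\mathcal A(Z,Z)\in-f^{\rm ap}+\cG,\qquad \mathcal B(X^{\rm ap},Z)+\tfrac12\mathcal B(Z,Z)=-\nabla\cdot G^{\rm ap}.
\end{equation}
Fix \(j_1=4j_0+40\). We make the bootstrap assumption
\[\mathcal E_Z:=\sum_{|\alpha|\le j_1}\tn{\p_{a,y}^\alpha Z}\le T^{-J_1}\quad\text{on }[0,T'].\]
Below, \(C\) denotes exponents that depend only on \(j_1\). At \(t=0\), we have \(Z=\p_tZ=0\), and \eqref{eq:Z} gives \(\p_t^2Z=-\Pi_0f^{\rm ap}-R\p_t^2G^{\rm ap}\). So the assumption holds initially when \(J\) is large.

We first verify \eqref{eq:A}. The assumption bounds the Eulerian \(H^{j_1}\) norm of the perturbation by \(T^C\). By \eqref{eq:MHD}, it then bounds all space-time derivatives of \(Z\) of order at most \(j_1-2\) by \(T^C\). If \(T'\ge1\), interpolation on unit time intervals shows that those of order at most \(j_0+4\) are \(O(T^{C-J_1/2})\) in \(L^2\cap L^\infty\). For large \(J_1\), \eqref{eq:A} therefore follows from the properties of \(X^{\rm ap}\). If \(T'\le1\), then \eqref{eq:A} follows from the local theory, since the data are within \(O(T^{-3/4})\) of a steady state.

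Now apply \(\p^\alpha\) to \eqref{eq:Z}. This expresses \(\mathcal A(X,\p^\alpha Z)\) and \(\mathcal B(X,\p^\alpha Z)\) through derivatives of the residual and three further kinds of terms.

The first kind consists of the forms evaluated at \((\p^{\alpha-\gamma}X^{\rm ap},\p^\gamma Z)\) with \(\gamma<\alpha\). We place the gradient on \(X^{\rm ap}\), using \(\nabla(ff')\in\cG\) and the symmetry of \(\mathcal B\). The resulting sources in Lemma \ref{lem:inhom} are bounded by \(T^C\tn{\p^\gamma Z}\).

The second kind consists of the forms evaluated at \((\p^{\alpha-\gamma}Z,\p^\gamma Z)\) with \(0<\gamma<\alpha\), or at \((Z,Z)\) if \(\alpha=0\). Each factor carries at most \(j_1\) spatial derivatives. The Sobolev product rule and Leibniz's rule for \(L_+L_-\) bound these sources by a constant times \(\mathcal E_Z^2\).

In the third kind, a \(y\)-derivative falls on \(B^2\). These terms are treated as above, except for those containing \(\p_a^2\p^\gamma Z\), where \(|\gamma|<|\alpha|\) and \(\gamma\) has fewer \(y\)-derivatives than \(\alpha\). Since \(2B\p_a=L_+-L_-\), such a factor is bounded by \(\tn{\p_a\p^\gamma Z}\).

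Apply Lemma \ref{lem:inhom} inductively, first in \(|\alpha|\) and then in the number of \(y\)-derivatives. We obtain
\[\mathcal E_Z\le T^C(T^{-J}+\mathcal E_Z^2).\]
Choosing \(J_1\), and then \(J\), large improves the bootstrap assumption. The solution therefore extends smoothly to \([0,T]\). Estimates \eqref{eq:valid1} and \eqref{eq:valid2} follow from \eqref{eq:close} and the bound on \(Z\).
\end{proof}

\section{Resonance and shear reversal}\label{sec5}

Set
\[c=-m\beta,\qquad y_A=c-\beta.\]
For large \(m\), we have \(y-c>B(y)\) on \([-2,\infty)\). If \(\varpi\) is supported in \([-1,1]\), then \(c_+(y)=y+\beta\) near \(y_A\), so \(c_+(y_A)=c\).

\subsection{Transmission to the Alfv\'en layer}

Let \(\vartheta\) be smooth, with \(\vartheta=0\) near \(t=0\) and \(\vartheta=1\) for \(t\ge1\). Let \(\gamma(\tau,y)\) be smooth, supported in \(|y|\le1\), and bounded together with its \(\tau\)-derivatives. We denote by \((\xi^r,g^r)\) the solution of \eqref{eq:linear} with \(Y=w=F=0\), zero initial data, and source
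\begin{equation}\label{eq:Gr}
G^r=2T^{-3/2}\vartheta(t)\re\big(e^{i(x-ct)}\gamma(t/T,y)\big)e_1.
\end{equation}
Write \(g^r=2\re\big(e^{ix}(iq,\p_yq)\big)\).

\begin{lemma}[Transmission]\label{lem:trans}
Let \(\varpi\) be supported in \([-1,1]\). There is a smooth, nowhere vanishing function \(q_*\) on \([-1,1]\), depending only on \(\beta,m,\chi\), such that for each \(z\in\mathbb R\),
\[\mathbf q_T(\tau):=iT^{3/2}e^{icT\tau}q(T\tau,y_A+z/T)\rightharpoonup\int q_*(y)\gamma(\tau,y)\,dy\]
weakly in \(L^2(0,1)\) as \(T\to\infty\).
\end{lemma}

\begin{proof}
Proposition \ref{prop:basic} and \eqref{eq:embed} give
\begin{equation}\label{eq:qbound}
\int_0^\tau|\mathbf q_T|^2\,d\tau'\lesssim1+\tau\qquad(\tau\ge0).
\end{equation}
It therefore suffices to prove convergence of the Laplace transforms. Fix \(\varsigma>0\), and put \(c'=c+i\varsigma/T\) and \(\Lambda=(U-c')^2-B^2\). Let a tilde denote integration in time against \(e^{ic't}\), applied to the coefficient of \(e^{ix}\). Then \(\Lambda\widetilde\xi=(i\widetilde q,\widetilde q')\), and the constraint becomes
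\begin{equation}\label{eq:ode}
(\widetilde q'/\Lambda)'-\widetilde q/\Lambda=i\widetilde G_1,\qquad \widetilde q\in H^1(\mathbb R).
\end{equation}

For \(|y|\ge2\), the homogeneous equation in the variable \(\zeta=y-c'\) is
\[\Psi''-\frac{2\zeta}{\zeta^2-\beta^2}\Psi'-\Psi=0.\]
Let \(\Psi\) be a nonzero solution that decays as \(\re\zeta\to-\infty\) and is real on \((-\infty,-\beta)\). Continue it holomorphically into the lower half-plane. The exponents at \(\zeta=\pm\beta\) are \(0\) and \(2\), so \(\Psi\) is continuous up to these points. Moreover, \(\Psi(-\beta)\ne0\). Otherwise \(\Psi=O((\zeta+\beta)^2)\), and integration by parts would give
\[\int_{-\infty}^{-\beta}\frac{\Psi'^2+\Psi^2}{\zeta^2-\beta^2}\,d\zeta=0.\]

Let \(q_-\) and \(q_+\) be the homogeneous solutions of \eqref{eq:ode} that equal \(\Psi(y-c')\) for \(y\le-2\) and \(\Psi(c'-y)\) for \(y\ge2\), respectively. Their Wronskian \(\mathcal W=(q_-q_+'-q_-'q_+)/\Lambda\) is constant in \(y\). On \([-2,2]\), \(\Lambda\) converges uniformly to a positive function as \(T\to\infty\). Hence \(q_+\) and \(\mathcal W\) converge to limits \(q_+^0\) and \(\mathcal W^0\) that do not depend on \(\varsigma\) or \(\varpi\). The same integration by parts shows that the real function \(q_+^0\) has no zero on \([-2,\infty)\).

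For \(y\le-2\), Green's identity gives \(\mathcal W\widetilde q=iq_-\int q_+\widetilde G_1\,dy\). Evaluating at \(y_A+z/T\), we find
\[\mathcal W\int_0^\infty e^{-\varsigma\tau}\mathbf q_T\,d\tau\longrightarrow-\Psi(-\beta)\int_0^\infty\!\!\int e^{-\varsigma\tau}q_+^0(y)\gamma(\tau,y)\,dy\,d\tau.\]
For a nonzero \(\gamma\ge0\), the right-hand side does not vanish. Then \eqref{eq:qbound} forces \(\mathcal W^0\ne0\). The lemma follows with \(q_*=-\Psi(-\beta)q_+^0/\mathcal W^0\).
\end{proof}

\subsection{Choice of the initial data}

We drive the layer weakly for a long time and then give it a short, strong pulse. The two contributions interfere in the quadratic expression for \(w^Q\), while the pulse is too short for the drift to act back on the waves. Let \(0<A_1<1<A_2\), choose \(\delta>0\) with \(A_2^3\delta^{1/2}\le A_1^3\), and set
\[f^*(\tau)=A_1+A_2\delta^{-1}\mathbf 1_{[1-\delta,1]}(\tau).\]
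In the next lemma and in the proof of Theorem \ref{thm:scale}(ii), the constants \(C\) and the implicit constants depend only on \(\beta,m,\chi\), unless stated otherwise.

\begin{lemma}[Resonant data]\label{lem:data}
There are Gevrey \(v^0\) and \(\varpi\), with modes \(|k|\le n+1\) and support in \(|y|\le1\), and a function \(\gamma\) as in \eqref{eq:Gr}, such that for large \(T\) and \(0\le\tau\le1\),
\begin{gather}
\Big\|f^*+\int q_*(y)\gamma(\cdot,y)\,dy\Big\|_{L^2(0,1)}\le A_1^3,\qquad T\|G^0-G^r\|_{\cX[0,T]}\le A_1^3,\label{eq:data1}\\
T\|G^r\|_{\cX[0,T\tau]}\lesssim\|f^*\|_{L^2(0,\tau)}+A_1^3.\label{eq:data2}
\end{gather}
\end{lemma}

\begin{proof}
Gevrey functions are dense in \(L^2(\mathbb R)\). By Plancherel's theorem, there is a complex Gevrey function \(\phi\) such that
\[f(\tau)=-q_*(0)\int\phi(y)e^{-i\tau y}\,dy\]
is within \(A_1^3/2\) of \(f^*\) in \(L^2(0,1)\). For small \(\rho>0\), set
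\[\gamma(\tau,y)=\rho^{-1}\phi(y/\rho)e^{-i\tau y/\rho},\qquad \varpi(y)=\chi(2y)/(2\rho).\]
As \(\rho\to0\), \(\gamma(\tau,\cdot)\) converges in \(H^{-1}(\mathbb R)\) to \(-f(\tau)/q_*(0)\) times the Dirac mass, uniformly in \(\tau\). The same holds, up to a factor \((m\beta)^j\), after multiplication by \((y-c)^j\). Fixing \(\rho\) small gives the first bound in \eqref{eq:data1}. It also gives \eqref{eq:data2}, because the derivatives of \(\vartheta\), the \(\tau\)-derivatives of \(\gamma\), and the \(L^\infty_t\) part of the norm contribute \(o(1)\) as \(T\to\infty\).

Let \(\phi_1=4in(n+1)B^2\rho^{-1}\phi(y/\rho)\). Let \(\phi_2\) be a Gevrey cutoff, supported in \(|y|\le1/2\), that equals one on the support of \(\phi_1\). For large \(N\), define
\[v^0=(-\p_y,\p_x)\,2\re\Big(\frac{\phi_1}{iN}e^{i((n+1)x-Ny)}-\frac{\phi_2}{iN}e^{i(-nx+Ny)}\Big).\]
Both waves have \(\sigma\approx-N/|k|\). We may therefore apply \eqref{eq:decay} with \(N/(n+1)\) in place of \(N\), and the norm on its right-hand side is bounded uniformly in \(N\). Thus \(T^{3/4}g^L\) is \(O(N^{-1})\) in \(L^1_tL^2\cap L^\infty_tL^2\). Here and below, constants in the error terms may depend on \(\phi\) and \(\rho\). Solving \(\Box_0\xi_1^L=-g_1^L\), we obtain
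\[T^{3/4}\xi_1^L=2\re\sum_{l=1}^2\phi_l\,e^{i(k_lx+\eta_ly)}\,\frac{e^{-ik_lc_-t}-e^{-ik_lc_+t}}{2ik_lB}+O(N^{-1}),\]
where \((k_1,\eta_1)=(n+1,-N)\) and \((k_2,\eta_2)=(-n,N)\). The error is measured in \(L^\infty_tL^2\), with up to two \(D_0\)-derivatives. By \eqref{eq:embed}, it contributes \(O(N^{-1})+o(1)\) to \(T\|G^0\|_\cX\). We now fix \(N\) large.

It remains to compute \(\frac12\p_x\) of the square of the main term. Products of total mode zero disappear. On \(|y|\le1/2\), the speeds \(c_\pm\) are affine, with slopes \(1\pm1/m+O(T^{-1})\). Every other product has a phase with a nonzero slope, bounded away from zero as \(T\to\infty\), except for the one in \eqref{eq:resonance} and its conjugate. Each nonresonant product is \(O(\langle t\rangle^{-1})\) in \(H^{-1}_y\), so it contributes \(o(1)\) to \(T\|G^0\|_\cX\). For the resonant product,
\[(n+1)c_--nc_+=c+\frac y{\rho T},\]
and its contribution to \(T^{3/2}G_1^0\) is
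\[2\re\Big(-\frac{i\phi_1\phi_2}{4n(n+1)B^2}\,e^{i(x-ct)}e^{-ity/(\rho T)}\Big)=2\re\big(e^{i(x-ct)}\gamma(t/T,y)\big).\]
Inserting \(\vartheta\) causes another \(o(1)\) error. This proves the second bound in \eqref{eq:data1}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:scale}}

\begin{proof}[Proof of Theorem \ref{thm:scale}(ii)]
Take the data of Lemma \ref{lem:data}, and let \(t_*=(1-\delta)T\).

\step{Step 1. The model is close to the linear response.} By \eqref{eq:basic}, \eqref{eq:data2}, and \eqref{eq:sup},
\begin{equation}\label{eq:stages}
\begin{alignedat}{3}
T(\|\xi^r\|_\cX+\|g^r\|_\cZ)&\lesssim A_1,&\qquad T^{1/2}|\xi^r|_\infty&\lesssim A_1&\qquad&\text{on }[0,t_*],\\
T(\|\xi^r\|_\cX+\|g^r\|_\cZ)&\lesssim A_2\delta^{-1/2},&T^{1/2}|\xi^r|_\infty&\lesssim A_2&&\text{on }[0,T].
\end{alignedat}
\end{equation}
For the last bound, we split the integral in \eqref{eq:sup} at \(t_*\) and apply the Cauchy--Schwarz inequality on each part.

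The difference \((\xi^d,g^d)=(\xi^Q-\xi^r,g^Q-g^r)\) solves the linear problem with sources \(G^0-G^r\) and \(F=-2w^Q\p_xD_0\xi^Q\). Define
\[\mathsf d(t)=T\big(\|\xi^d\|_{\cX[0,t]}+\|g^d\|_{\cZ[0,t]}\big)+T^{1/2}\sup_{[0,t]}|\xi^d|_\infty.\]
As long as \(\mathsf d\le A_1\), \eqref{eq:stages} gives
\[T^2\|F\|+T^{3/2}\|F\|_{L^\infty}\lesssim\begin{cases}A_1^3,&t\le t_*,\\A_2^3\delta^{-1/2},&t_*\le t\le T.\end{cases}\]
Hence \eqref{eq:basic}, \eqref{eq:sup}, and \eqref{eq:data1} imply, for large \(T\),
\begin{equation}\label{eq:d}
\mathsf d\lesssim A_1^3+A_2^3\delta^{1/2}+o(1)\lesssim A_1^3.
\end{equation}
If \(A_1\) is small, depending only on \(\beta,m,\chi\), this improves the assumption \(\mathsf d\le A_1\). By Lemma \ref{lem:model}, the model is solvable on \([0,T]\), and Proposition \ref{prop:valid} applies.

\step{Step 2. The waves in the layer.} Let \(t=T\) and \(y=y_A+z/T\), with \(z\in\{0,2\pi\}\). In this step \(L_\pm=D_0\pm\beta\p_x\). Write \(L_-\xi_1^r=2\re(e^{ix}u)\). Since \(L_+L_-\xi_1^r=-g_1^r\),
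\[T^{1/2}e^{icT}u(T,y_A+z/T)=-\int_0^1e^{-iz(1-\tau)}\mathbf q_T(\tau)\,d\tau.\]
By Lemma \ref{lem:trans} and \eqref{eq:data1}, for large \(T\) this equals
\[\int_0^1e^{-iz(1-\tau)}f^*(\tau)\,d\tau+O(A_1^3)=\begin{cases}A_1+A_2+O(A_1^3),&z=0,\\A_2+O(A_1^3),&z=2\pi.\end{cases}\]

The other channel is negligible. Indeed, \((\p_t+c\p_x)\xi^r\) solves the linear problem with source \((\p_t+c\p_x)G^r\). This source has \(\cX\) norm \(o(T^{-1})\), so \eqref{eq:basic} and \eqref{eq:sup} bound the solution by \(o(T^{-1/2})\) in \(L^\infty\). At our two points, \(L_+=\p_t+(c+z/T)\p_x\), and therefore \(L_+\xi^r=o(T^{-1/2})\). Finally, \(|\xi_2^r|_\infty=o(T^{-1/2})\) by the Sobolev inequality, as in \eqref{eq:sup}.

\step{Step 3. Reversal.} Near \(y_A\),
\[w^Q=\frac1{4\beta}\Big(\ov{|L_-\xi^Q|^2}-\ov{|L_+\xi^Q|^2}\Big).\]
Step 2 and \eqref{eq:d} give
\[T\big(w^Q(T,y_A+2\pi/T)-w^Q(T,y_A)\big)\le\frac{A_2^2-(A_1+A_2)^2}{2\beta}+CA_1^3A_2\le-\frac{A_1A_2}{2\beta},\]
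after decreasing \(A_1\) once more. By \eqref{eq:valid1} and the mean value theorem,
\[\inf_y\p_yV(T,y)\le1-\frac{A_1A_2}{4\pi\beta}+o(1).\]
With \(A_1\) fixed, we choose \(A_2\) so large that the right-hand side is less than \(-M\). This choice is made before that of \(\delta\) and of the data.

Since \(2\beta\p_x=L_+-L_-\) near \(y_A\), Step 2 also shows that \(\|\p_x\xi^Q(T)\|_{L^\infty}\approx A_2T^{-1/2}\). Now \(\widetilde b(t,X)=B(y)\p_aX\) and \eqref{eq:valid2} give \(\|\widetilde b(T)-(B,0)\|_{L^\infty}\approx A_2\mu^{2/3}\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}(i)]
Set \(T=c_0\mu^{-4/3}\). The data then have the form used in Section \ref{sec2}, with \((v^0,\varpi)\) replaced by \((c_0^{3/4}v^0,c_0\varpi)\). For \(j=2\), the right-hand side of \eqref{eq:tame} is at most \(Cc_0^{3/2}T^{-1}\), where \(C\) is independent of \(c_0\). As long as \(|\xi^Q|_\infty\le T^{-1/2}\), Lemma \ref{lem:model} and \eqref{eq:embed} therefore give
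\[|\xi^Q|_\infty\le Cc_0^{3/2}T^{-1/2},\qquad |\p_yw^Q|\le Cc_0^3.\]
For small \(c_0\), these bounds hold on all of \([0,T]\), and Proposition \ref{prop:valid} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose \(m\) so large that Theorem \ref{thm:scale} applies and \(b_{\rm in}=(\chi/m,0)\) has norm less than \(\varepsilon/2\). Take \(v^0\) and \(\varpi\) from Theorem \ref{thm:scale}(ii). They are Gevrey and do not depend on \(\mu\). Hence \(v_{\rm in}=\mu v^0+\mu^{4/3}\varpi e_1\) has norm less than \(\varepsilon/2\) for small \(\mu\), and the conclusion holds with \(T=\mu^{-4/3}\).
\end{proof}

\end{document}
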